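\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry,hyperref}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thrm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\s}{\mathcal{S}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\la}{\lambda}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\cat}{\mathcal{C}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\im}{im}

\begin{document}
\title[Ext-quivers of Iwahori--Hecke algebras]{The Ext-quivers and Loewy structure of Iwahori--Hecke algebras at complex roots of unity}
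\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At a complex root of unity of order at least $3$, we prove that the Schur functor preserves $\Ext^1$ between the simple modules which it does not annihilate. This determines the Ext-quiver of every block of the Iwahori--Hecke algebra of the symmetric group. We deduce the analogue of Martin's Conjecture for these algebras: every indecomposable projective module in a block of weight $w$ is rigid, with Loewy length $2w+1$.
\end{abstract}
\maketitle
\pagestyle{plain}

\section{Introduction}
Fix an integer $e\ge2$ and a primitive $e$th root of unity $\zeta\in\C$. Let $\h_n=\h_{\C,\zeta}(\mathfrak S_n)$ be the \textit{Iwahori--Hecke algebra} of the symmetric group, and let $\s_n=\s_\zeta(n,n)$ be the corresponding \textit{$q$-Schur algebra}. A partition is \textit{$e$-regular} if no positive part occurs $e$ or more times, and is \textit{$e$-singular} otherwise.

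The simple $\s_n$-modules $L^\la$ and the Specht modules $S^\la$ for $\h_n$ are indexed by the partitions $\la$ of $n$; we use the labelling of Dipper and James. When $\la$ is $e$-regular, the head $D^\la$ of $S^\la$ is simple, and every simple $\h_n$-module arises exactly once in this way. We write $P^\la$ for the projective cover of $D^\la$. The \textit{Schur functor} is an exact functor from $\s_n$-modules to $\h_n$-modules. It takes $L^\la$ to $D^\la$ when $\la$ is $e$-regular, and to zero otherwise.

The composition factors of $S^\la$ and $P^\la$ have been known since Ariki~\cite{Ariki} proved the conjecture of Lascoux, Leclerc and Thibon~\cite{LLT}: they are obtained by evaluating the $v$-decomposition numbers $d_{\la\mu}(v)$ at $v=1$. The next problem is to describe how these factors fit together. This means finding the \textit{Ext-quiver}, which has $\dim\Ext^1_{\h_n}(D^\la,D^\mu)$ arrows from $\la$ to $\mu$, and the radical layers of the modules $P^\la$.

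For $\s_n$, both questions are answered by the fact that its blocks are Koszul~\cite{SVV,Mak}. This gives only a lower bound for the Ext-quiver of $\h_n$. Indeed, the Schur functor induces an injection
\begin{equation}\label{eq comparison}
\Ext^1_{\s_n}(L^\la,L^\mu)\longrightarrow\Ext^1_{\h_n}(D^\la,D^\mu),
\end{equation}
but a module with head $L^\la$, socle $L^\mu$ and only $e$-singular factors in between would give an extension outside its image. Such modules exist when $e=2$. The comparison of extensions under the Schur functor was studied by Doty, Erdmann and Nakano~\cite{DEN}, and the lower bound was used by Ariki, Lyle and Speyer~\cite{ALS} to find subquivers of the Ext-quiver of $\h_n$.

Most earlier work concerns symmetric groups in characteristic $p$. There, Martin conjectured that the indecomposable projective modules in a block of weight $w<p$ all have Loewy length $2w+1$. This holds for $w=2$ by Scopes~\cite{Scopes2}, for $w=3$ by Tan~\cite{TanMartin}, and for Rouquier blocks by Chuang and Tan~\cite{CT2}. The Ext-quivers of blocks of abelian defect are known to be bipartite in weights $2$ and $3$~\cite{CT1,FT}, and extensions in Rouquier blocks of any defect were studied by Geranios, Kleshchev and Morotti~\cite{GKM}. To our knowledge, neither the Ext-quiver nor the Loewy length of a general block of $\h_n$ has been determined, even over $\C$.

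We solve both problems over $\C$ for all $e\ge3$ and all weights, by proving that \eqref{eq comparison} is an isomorphism. Our proof uses Hodge theory. It has consequences in large characteristic for fixed $e$, but it proves nothing about symmetric groups, where $e=p$.

One step of the proof resembles a technique in Low's work on adjustment matrices~\cite[\S3.3]{Low}, which extends an argument of Fayers. Low compares the number $\epsilon_j$ of normal nodes of residue $j$ for the simple modules in question, and applies an exact functor which annihilates all those with the wrong value. The numbers $\epsilon_j$ do not distinguish $e$-singular from $e$-regular labels. We introduce a number $\epsilon_\delta$ attached to the null root, and apply functors chosen according to its least value on the unwanted composition factors.

Section~\ref{background} collects the results that we quote. In section~\ref{section ext}, we state our main theorems and define $\epsilon_\delta$. We prove that \eqref{eq comparison} is an isomorphism in section~\ref{section comparison}, and obtain the Loewy structure in section~\ref{section loewy}.

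\section{Background}\label{background}
From now on $e\ge3$, and all modules are finite dimensional. We write $\rad_kM$ for $\rad^kM/\rad^{k+1}M$. A module is \textit{rigid} if its radical series and socle series coincide.

\subsection{$v$-decomposition numbers}
A block of $\s_n$ or $\h_n$ is determined by the common $e$-core of the partitions lying in it, and its \textit{weight} is their common $e$-weight. Let $d_{\la\mu}(v)\in\mathbb N[v]$ be the coefficients of the canonical basis of the Fock space. We have $d_{\mu\mu}(v)=1$, while $d_{\la\mu}(v)$ is divisible by $v$ when $\la\neq\mu$. For $e$-regular $\mu$, these polynomials are computed by the LLT algorithm~\cite{LLT}. Put
$$c_{\la\mu}(v):=\sum_\nu d_{\nu\la}(v)d_{\nu\mu}(v),$$
and let $\sigma_e(\la)\in\{\pm1\}$ denote the relative $e$-sign of $\la$ (see~\cite[\S2.1]{Low}).

\begin{thrm}\label{v facts}
Let $\la$ and $\mu$ be partitions of $n$.
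\begin{enumerate}
\item \textup{\cite[Theorem 2.4]{TanParity}} The polynomial $d_{\la\mu}(v)$ is even if $\sigma_e(\la)=\sigma_e(\mu)$, and is odd otherwise.
\item \textup{\cite{CMT}} If $\la$ and $\mu$ have the same first row, or the same first column, then deleting it from both does not change $d_{\la\mu}(v)$.
\end{enumerate}
\end{thrm}

\subsection{The grading on $\h_n$}
Brundan and Kleshchev~\cite{BK1} identified each block of $\h_n$ with a cyclotomic Khovanov--Lauda--Rouquier algebra, which is graded. Let $H$ be its graded basic algebra, normalised so that the self-dual simple modules lie in degree $0$. Let $1_\la\in H$ be the primitive idempotent corresponding to $D^\la$.

\begin{thrm}\label{graded hecke}
Suppose that the block has weight $w$.
\begin{enumerate}
\item \textup{\cite{BK2}} The graded dimension of $1_\la H1_\mu$ is $c_{\la\mu}(v)$. Each $S^\la$ has a grading in which the graded multiplicity of $D^\mu$ is $d_{\la\mu}(v)$.
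\item \textup{\cite{HM}} There is a linear form $\tau$ on $H$, vanishing outside degree $2w$, such that $(a,b)\mapsto\tau(ab)$ is symmetric and non-degenerate.
\end{enumerate}
\end{thrm}

\subsection{Sheaves on the cyclic quiver}\label{section sheaves}
Let $I=\Z/e\Z$. We denote the standard basis of $\mathbb N^I$ by $\{\alpha_i\}$, and put $\delta=\sum_i\alpha_i$. For an $I$-graded complex vector space $V$ of dimension vector $\bd$, let
$$E_\bd=\bigoplus_{i\in I}\Hom(V_i,V_{i+1}),\qquad G_\bd=\prod_{i\in I}GL(V_i).$$
We work in the $G_\bd$-equivariant derived category of $E_\bd$, with complex coefficients. Write $\Hom^*(F,F')=\bigoplus_k\Hom(F,F'[k])$. A \textit{morphism} will mean an element of $\Hom^*$, so we usually suppress shifts. There are finitely many nilpotent orbits $O\subseteq E_\bd$, and their stabilisers are connected. Hence the simple equivariant perverse sheaves with nilpotent support are the intersection complexes $\IC_O$.

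Let $*$ denote Lusztig's induction product~\cite[\S9.2]{Lus}. It is an associative bifunctor which commutes with Verdier duality up to shift. Let $U_\ba$ be the skyscraper sheaf at $0\in E_\ba$. Then
\begin{equation}\label{eq product}
U_{\ba_1}*\dots*U_{\ba_r}=\pi_*\C_Z.
\end{equation}
Here $Z$ is the variety of pairs $(x,V^\bullet)$, where $0=V^0\subseteq\dots\subseteq V^r=V$ is a graded flag with $\dim V^t/V^{t-1}=\ba_t$ and $x\in E_\bd$ satisfies $xV^t\subseteq V^{t-1}$, and $\pi$ forgets the flag. By the decomposition theorem, \eqref{eq product} is a direct sum of shifts of sheaves $\IC_O$. We call the product \textit{complete} if every $\ba_t$ is one of the $\alpha_i$.

\begin{thrm}\textup{(\cite[\S9.2]{Lus}; see~\cite[Lecture 1]{Sch} for the equivariant formulation)}\label{restriction}
We have $F_1*F_2*F_3=\mathrm{Ind}(F_1\boxtimes F_2\boxtimes F_3)$, where $\mathrm{Ind}$ has a left adjoint $\mathrm{Res}$. If $X$ is a complete product, then $\mathrm{Res}\,X$ is a finite direct sum of shifts of objects $X_1\boxtimes X_2\boxtimes X_3$ in which each $X_t$ is a complete product.
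\end{thrm}

\subsection{The quiver Schur algebra}\label{section quiver schur}
Fix $\bd$. Let $\cat$ be the category of finite direct sums of shifts of summands of the products \eqref{eq product} on $E_\bd$. Let $\bI$ be the direct sum of the sheaves $\IC_O$ lying in $\cat$, and put
$$A=\Hom^*(\bI,\bI).$$
This is the basic algebra of the \textit{quiver Schur algebra} of Stroppel and Webster. It is non-negatively graded, and $A_0$ is spanned by the projections $1_O$. Let $f\in A$ be the sum of those $1_O$ for which $\IC_O$ is a summand of a complete product.

We need the level one case of the following results. At level one, the cyclotomic quiver Schur algebra of~\cite{SW} is a quotient of the quiver Schur algebra itself.

\begin{thrm}\label{quiver schur}
Given a block of $\s_n$, there are a dimension vector $\bd$ and a finite dimensional graded quotient $S$ of $A$ with the following properties.
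\begin{enumerate}
\item \textup{\cite{SW}} $S$ is the basic algebra of the block, $fSf$ is the graded basic algebra $H$ of the corresponding block of $\h_n$, and $M\mapsto fM$ is the Schur functor.
\item \textup{\cite{Mak}} $S$ is Koszul. In particular, it is generated by $S_0$ and $S_1$.
\end{enumerate}
\end{thrm}

It is convenient to view an $S$-module $M$ as an additive functor on $\cat$, by setting
$$M(F):=\Hom^*(\bI,F)\otimes_AM.$$
Thus $M(\IC_O)=1_OM$, and a morphism $F\to F'$ induces a linear map $M(F)\to M(F')$. For fixed $F\in\cat$, the right $A$-module $\Hom^*(\bI,F)$ is projective, so $M\mapsto M(F)$ is exact. Every simple $S$-module is one of the one-dimensional modules $L_O$ on which $1_O$ acts as the identity. Note that $L_O(F)\ne0$ if and only if a shift of $\IC_O$ is a summand of $F$.

\subsection{The relative Hodge--Riemann relations}\label{section hodge}
Let $\pi\colon X\to\Sigma$ be a projective morphism of complex quasi-projective varieties, with $X$ smooth of pure dimension $N$. Let $\eta$ be the first Chern class of a $\pi$-ample line bundle. Fix a point of $\Sigma$, with fibre $B$, and put
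$$Y^m=\im\big(H^m_B(X,\C)\longrightarrow H^m(B,\C)\big).$$
This is the multiplicity space of the skyscraper sheaf at that point, in degree $m$, in $\pi_*\C_X$. It carries a pure Hodge structure of weight $m$. We write $C$ for the Weil operator, which acts on classes of type $(p,q)$ by $(\sqrt{-1})^{p-q}$, and we put $s(m)=(-1)^{m(m-1)/2}$.

\begin{thrm}\textup{(\cite[Th\'eor\`eme 5.3.1]{Saito}, \cite[\S2.1]{dCM})}\label{hodge}
The intersection pairing induces a perfect pairing $(\ ,\ )\colon Y^m\times Y^{2N-m}\to\C$. For $k\ge0$, the map $\eta^k\colon Y^{N-k}\to Y^{N+k}$ is an isomorphism. If $0\neq a\in Y^{N-k}$ and $\eta^{k+1}a=0$, then
$$s(N-k)\,(Ca,\eta^k\bar a)>0.$$
\end{thrm}

\section{Ext-quivers}\label{section ext}
\subsection{The main theorems}
The following result is proved in section~\ref{section comparison}.

\begin{thrm}\label{main comparison}
Suppose that $e\ge3$. For all $e$-regular partitions $\la$ and $\mu$ of $n$, the Schur functor induces an isomorphism
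$$\Ext^1_{\s_n}(L^\la,L^\mu)\cong\Ext^1_{\h_n}(D^\la,D^\mu).$$
\end{thrm}

Its consequences are drawn in section~\ref{section loewy}. Part (3) below contains the analogue of Martin's Conjecture.

\begin{thrm}\label{main loewy}
Suppose that $e\ge3$. Let $\la$ and $\mu$ be $e$-regular partitions lying in a block of $\h_n$ of weight $w$, with graded basic algebra $H$.
\begin{enumerate}
\item $H$ is generated by $H_0$ and $H_1$.
\item $\dim\Ext^1_{\h_n}(D^\la,D^\mu)$ is the coefficient of $v$ in $d_{\la\mu}(v)+d_{\mu\la}(v)$.
\item $P^\la$ is rigid, and has Loewy length $2w+1$.
\item The radical layers of $P^\la$ and $S^\la$ are given by
$$\sum_{k\ge0}[\rad_kP^\la:D^\mu]v^k=c_{\la\mu}(v),\qquad\sum_{k\ge0}[\rad_kS^\la:D^\mu]v^k=d_{\la\mu}(v).$$
\end{enumerate}
\end{thrm}

\begin{remark}
Both theorems fail when $e=2$. In that case $\h_2\cong\C[x]/(x^2)$ is a block of weight $1$ and Loewy length $2$. Its simple module has a non-split self-extension, whereas no simple $\s_2$-module does.
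\end{remark}

\subsection{Lifting extensions}
For the rest of sections~\ref{section ext} and~\ref{section comparison}, we fix a block and use the notation of Theorem~\ref{quiver schur}. We call an $S$-module $M$ \textit{singular} if $fM=0$. We call $M$ \textit{reduced} if it is generated by $fM$ and has no non-zero singular submodule. The next lemma is standard.

\begin{lem}\label{lifting}
Let $L$ and $L'$ be non-singular simple $S$-modules.
\begin{enumerate}
\item The map $\Ext^1_S(L,L')\to\Ext^1_H(fL,fL')$ is injective.
\item Let $0\to fL'\to X\to fL\to0$ be an exact sequence of $H$-modules. There is a reduced $S$-module $M$ with submodules $M_0\subseteq M_1$ such that
$$fM=X,\qquad fM_0=fL',\qquad M_0\cong L',\qquad M/M_1\cong L,$$
and $M_1/M_0$ is singular.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $M$ be an extension of $L$ by $L'$ with $fM=fL'\oplus X_0$ as an $H$-module. Since $fSX_0=X_0$, the non-zero submodule $SX_0$ does not contain $L'$. It is therefore a complement to $L'$.

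(2) Let $M$ be the quotient of $Sf\otimes_HX$ by its largest singular submodule. Then $M$ is reduced and $fM=X$. Let $M_0$ be the submodule generated by $fL'\subseteq X$, and let $M_1/M_0$ be the largest singular submodule of $M/M_0$. Both $M_0$ and $M/M_1$ are reduced, and the Schur functor takes them to $fL'$ and $fL$. A reduced module $Q$ with $fQ$ simple is itself simple, because each non-zero submodule contains $fQ$. Since a non-singular simple module is determined by its image under the Schur functor, the result follows.
\end{proof}

\subsection{The depth of a simple module}
\begin{definition}
A \textit{word} is a product \eqref{eq product}, possibly empty, in which each $\ba_t$ is either $\delta$ or one of the $\alpha_i$. Its \textit{depth} is the number of factors equal to $U_\delta$.
\end{definition}

\begin{lem}\label{words}
Every $\IC_O$ in $\cat$ is, up to shift, a summand of a word.
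\end{lem}
\begin{proof}
It suffices to prove this for the sheaves $U_\ba$, where $\ba=(a_i)_{i\in I}$. We use induction on $\sum a_i$.

Suppose that $a_j=0$ for some $j$. Take the complete product consisting of $a_{j+1}$ factors $U_{\alpha_{j+1}}$, followed by $a_{j+2}$ factors $U_{\alpha_{j+2}}$, and so on. The condition $xV^t\subseteq V^{t-1}$ forces $x=0$, so this product is a non-zero direct sum of shifts of $U_\ba$.

Now suppose that every $a_i$ is positive. It is enough to show that $U_\ba$ is a summand of $U_\delta*U_{\ba-\delta}=\pi_*\C_Z$. Here $Z$ is the total space of the vector bundle
$$\mathcal E=\bigoplus_{i\in I}\Hom(V_i/W_i,W_{i+1})$$
over the variety $B=\prod_i\mathbb P(V_i)$ of tuples of lines $W_i\subseteq V_i$. The rank of $\mathcal E$ equals $\dim B$. Pull-back to $B$, the Gysin map of the zero section, restriction to the zero section and integration over $B$ give morphisms
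$$U_\ba\to\pi_*\C_B\to\pi_*\C_Z\to\pi_*\C_B\to U_\ba,$$
whose composite is multiplication by $\int_Bc_{\mathrm{top}}(\mathcal E)$. Writing $h_i=c_1(W_i^*)$, we have
$$c_{\mathrm{top}}(\mathcal E^*)=\prod_{i\in I}\ \sum_{m_i=0}^{a_i-1}h_i^{a_i-1-m_i}h_{i+1}^{m_i}.$$
A term of this product equals $\prod_ih_i^{a_i-1}$ exactly when all the $m_i$ are equal. The integral is therefore $\pm\min_ia_i$, which is non-zero.
\end{proof}

\begin{definition}
The \textit{depth} $\epsilon_\delta(L)$ of a simple $S$-module $L$ is the least depth of a word $F$ with $L(F)\ne0$.
\end{definition}

This is well defined by Lemma~\ref{words}. The words of depth $0$ are the complete products, so $L$ is singular if and only if $\epsilon_\delta(L)>0$. The following observation resembles the comparison of normal nodes in~\cite[\S3.3]{Low}.

\begin{prop}\label{least depth}
Let $Q$ be a non-zero singular $S$-module. There are words $K$ and $K'$ such that $Q(K*U_\delta*K')\neq0$, while $Q(K*X*K')=0$ for every complete product $X$ on $E_\delta$.
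\end{prop}
\begin{proof}
Let $L$ be a composition factor of $Q$ for which $k=\epsilon_\delta(L)$ is least. Then $k\ge1$. Choose a word $F$ of depth $k$ with $L(F)\neq0$, and write $F=K*U_\delta*K'$. By exactness, $Q(F)\ne0$. Each $K*X*K'$ is a word of depth $k-1$, so every composition factor of $Q$ vanishes on it.
\end{proof}

\subsection{Outline of the proof of Theorem~\ref{main comparison}}
We must show that the module $M_1/M_0$ of Lemma~\ref{lifting} is zero. If it is not, we choose $K$ and $K'$ by Proposition~\ref{least depth}, and replace the factor $U_\delta$ between them by the constant sheaves on the coordinate subspaces of $E_\delta$. These sheaves form a cube with two anticommuting differentials. The module $M_1/M_0$ is then supported at a single corner of the cube. On the other hand, Theorem~\ref{hodge} implies that the differentials satisfy a $\partial\bar\partial$-lemma on every simple module. A diagram chase shows that these two facts cannot both hold when $M$ is reduced.

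\section{Proof of the comparison theorem}\label{section comparison}
In this section, $K$ and $K'$ are words whose dimension vectors add up to $\bd-\delta$.

\subsection{The cube}\label{section cube}
The space $E_\delta\cong\C^I$ has a coordinate $x_j$ for each arrow $j\to j+1$, and $T=G_\delta$ is a torus. Let $t_j\in H^2_T(\mathrm{pt})$ be the weight of $T$ on the $j$th coordinate axis. Since the arrows form an oriented cycle,
\begin{equation}\label{eq sum}
\sum_{j\in I}t_j=0.
\end{equation}
For $J\subseteq I$, let $\C_J$ be the constant sheaf on the subspace where $x_j=0$ for all $j\notin J$. Thus $\C_\varnothing=U_\delta$.

\begin{lem}\label{complete}
The complete products on $E_\delta$ are exactly the sheaves $\C_J$ with $\varnothing\neq J\neq I$.
\end{lem}
\begin{proof}
A complete product on $E_\delta$ corresponds to a total order on $I$. It equals $\C_J$, where $J$ is the set of $j$ such that $j+1$ precedes $j$. An orientation of a cycle comes from a total order if and only if its edges do not all point the same way round.
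\end{proof}

For $j\notin J$, let $u_j\colon\C_J\to\C_{J\cup\{j\}}$ be the Gysin morphism, and let $r_j\colon\C_{J\cup\{j\}}\to\C_J$ be restriction. These are Verdier dual to each other. The coordinate hyperplanes meet transversally, so morphisms with different subscripts commute. Moreover, $u_jr_j$ and $r_ju_j$ are both multiplication by $t_j$.

Order $I$ as $0<1<\dots<e-1$, and let $n(J,j)$ be the number of elements of $J$ less than $j$. Define endomorphisms $\partial$ and $\partial'$ of $\bigoplus_J\C_J$, whose restrictions to $\C_J$ are
$$\partial=\sum_{j\notin J}(-1)^{n(J,j)}u_j,\qquad\partial'=\sum_{j\in J}(-1)^{n(J,j)}r_j.$$
The usual cancellation in a Koszul complex, together with \eqref{eq sum}, gives
\begin{equation}\label{eq relations}
\partial^2=0,\qquad\partial'^2=0,\qquad\partial\partial'+\partial'\partial=\sum_{j\in I}t_j=0.
\end{equation}
Now put
$$F_J=K*\C_J*K',\qquad F^{(k)}=\bigoplus_{|J|=k}F_J.$$
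We keep the names $u_j$, $r_j$, $\partial$ and $\partial'$ for the induced morphisms, so \eqref{eq relations} still holds. By Lemma~\ref{complete}, $F_J$ lies in $\cat$ whenever $J\ne I$. As $e\ge3$, the objects $F^{(0)}$, $F^{(1)}$ and $F^{(2)}$ all lie in $\cat$.

We also need a geometric description. We have $F_J=\pi_*\C_{Z_J}$, where $Z_J$ consists of pairs $(x,V^\bullet)$ as in \eqref{eq product} for the word $K*U_\delta*K'$, except that the arrows in $J$ may act non-trivially on the distinguished subquotient of dimension $\delta$. Each $Z_J$ is a vector bundle over the same flag variety. For $j\notin J$, the variety $Z_J$ is a subbundle of corank one in $Z_{J\cup\{j\}}$, and $u_j$ and $r_j$ are induced by the Gysin and restriction maps of this divisor.

\subsection{Reduced modules}
\begin{lem}\label{factorisation}
Let $X$ be a summand of a complete product on $E_\bd$. Every morphism $X\to F^{(0)}$ factors through $\partial'\colon F^{(1)}\to F^{(0)}$, and every morphism $F^{(0)}\to X$ factors through $\partial\colon F^{(0)}\to F^{(1)}$.
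\end{lem}
\begin{proof}
The two statements are Verdier dual, so we prove the first. We may assume that $X$ is a complete product. By Theorem~\ref{restriction}, Lemma~\ref{complete} and the K\"unneth formula, the functor $\Hom^*(X,K*-*K')$ is a direct sum of functors of the form
$$\Hom^*(X_1,K)\otimes\Hom^*(\C_J,-)\otimes\Hom^*(X_3,K')$$
with $J\neq\varnothing$. Choose $j\in J$. Both $\Hom^*(\C_J,\C_{\{j\}})$ and $\Hom^*(\C_J,\C_\varnothing)$ are generated over $H_T^*(\mathrm{pt})$ by the restriction morphism. Hence composition with $r_j$ maps the first onto the second. It follows that $\Hom^*(X,F^{(1)})\to\Hom^*(X,F^{(0)})$ is surjective.
\end{proof}

\begin{cor}\label{reduced}
If $M$ is a reduced $S$-module, then $\partial'\colon M(F^{(1)})\to M(F^{(0)})$ is surjective and $\partial\colon M(F^{(0)})\to M(F^{(1)})$ is injective.
\end{cor}
\begin{proof}
As $M$ is generated by $fM$, the space $M(F^{(0)})$ is spanned by the images of the maps $M(X)\to M(F^{(0)})$ induced by morphisms $X\to F^{(0)}$, with $X$ as in Lemma~\ref{factorisation}. This gives the first statement.

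Suppose that $y\in M(F^{(0)})$ and $\partial y=0$. The set $\{\phi y\mid\phi\in\Hom^*(F^{(0)},\bI)\}$ is a submodule of $M$. It is singular by Lemma~\ref{factorisation}, and so it is zero. Since $F^{(0)}$ is a direct sum of shifts of summands of $\bI$, we get $y=0$.
\end{proof}

\subsection{Simple modules}
The next proposition is a version of the $\partial\bar\partial$-lemma of K\"ahler geometry~\cite{DGMS}. Applying harmonic theory to the Gysin and restriction maps of a normal crossing divisor is a known technique in the study of degenerations; see~\cite[\S4.2]{Saito} and~\cite{GN,BGS}. We give the argument in the form that we need.

\begin{prop}\label{ddbar}
Let $L$ be a simple $S$-module, and let $y\in L(F^{(1)})$.
\begin{enumerate}
\item If $\partial'y=0$, then $\partial(y-\partial'z)=0$ for some $z\in L(F^{(2)})$.
\item If $\partial y=0$ and $y\in\partial'L(F^{(2)})$, then $y\in\partial L(F^{(0)})$.
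\end{enumerate}
\end{prop}
\begin{proof}
\textit{Step 1: passing to a slice.} Write $L=L_O$ and fix $x_0\in O$. Choose a smooth locally closed subvariety $\Sigma\subseteq E_\bd$ through $x_0$, whose tangent space there is complementary to that of $O$. After shrinking $\Sigma$, the action map $G_\bd\times\Sigma\to E_\bd$ is smooth and $\Sigma\cap\overline O=\{x_0\}$. Let $i$ be the inclusion of $x_0$ in $\Sigma$. For any equivariant complex $F$ on $E_\bd$, put
$$Y(F)=\im\big(H^*(i^!(F|_\Sigma))\to H^*(i^*(F|_\Sigma))\big).$$
Since the action map is smooth, $\IC_{O'}|_\Sigma[-\dim O]$ is the intersection complex of $\Sigma\cap\overline{O'}$. When $O'=O$, this is a skyscraper sheaf, so $Y(\IC_O)$ is one-dimensional. When $O'\ne O$, its stalk at $x_0$ lies in negative degrees and its costalk lies in positive degrees, so $Y(\IC_{O'})=0$. Morphisms of positive degree act as zero on $Y(\bI)$. Hence the restriction of $Y$ to $\cat$ is the functor $L$.

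Set $Y_J=Y(F_J)$ for every $J\subseteq I$, including $J=I$, and let $\mathcal Y=\bigoplus_JY_J$. The operators $\partial$ and $\partial'$ act on $\mathcal Y$ and satisfy \eqref{eq relations}.

Let $X_J$ be the preimage of $\Sigma$ in $Z_J$. The map $G_\bd\times X_J\to Z_J$ is smooth, being a base change of the action map. Therefore $X_J$ is smooth of pure dimension $N_J=\dim Z_J-\dim O$, and is a divisor in $X_{J\cup\{j\}}$ for $j\notin J$. By proper base change, $Y_J=\bigoplus_mY_J^m$ is the space attached to $X_J\to\Sigma$ and $x_0$ in section~\ref{section hodge}. The maps
$$u_j\colon Y_J^m\to Y_{J\cup\{j\}}^{m+2},\qquad r_j\colon Y^m_{J\cup\{j\}}\to Y_J^m$$
are induced by the Gysin and restriction maps. They are real, and have Hodge types $(1,1)$ and $(0,0)$, so they commute with $C$. By the projection formula, they are adjoint to each other for the intersection pairings.

Take $\eta$ to be the pull-back of an ample class on the flag variety. It is relatively ample on every $X_J$, and commutes with all the $u_j$ and $r_j$.

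\textit{Step 2: a positive definite form.} Let $h$ act on $Y_J^m$ by the scalar $m-N_J$. By Theorem~\ref{hodge}, there is an operator $\Lambda$ on $\mathcal Y$, preserving each $Y_J$, such that $(\eta,h,\Lambda)$ is an $\mathfrak{sl}_2$-triple. Let $\omega=\exp(\eta)\exp(-\Lambda)\exp(\eta)$. If $a\in Y_J^{N_J-k}$ and $\eta^{k+1}a=0$, then
$$\omega\,\eta^la=(-1)^l\frac{l!}{(k-l)!}\,\eta^{k-l}a\qquad(0\le l\le k).$$
Define a sesquilinear form on $\mathcal Y$ by making the spaces $Y_J^m$ mutually orthogonal and setting
$$\langle a,b\rangle=s(m)\,(Ca,\omega\bar b)\qquad(a,b\in Y_J^m).$$
The Lefschetz decomposition is orthogonal for this form, and $s(m+2l)=(-1)^ls(m)$. So Theorem~\ref{hodge} shows that the form is positive definite, and in particular Hermitian.

Each of the operators $D=u_j$ and $D=r_j$ satisfies $[\eta,D]=0$ and $[h,D]=D$. That is, $D$ is a highest weight vector of weight one for the adjoint action, and so $\omega^{-1}D\omega=[\Lambda,D]$. For $a\in Y_J^m$ and $b\in Y^{m+2}_{J\cup\{j\}}$, we obtain
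$$\langle u_ja,b\rangle=s(m+2)\,(Ca,r_j\omega\bar b)=-\langle a,[\Lambda,r_j]b\rangle.$$
For $a\in Y^m_{J\cup\{j\}}$ and $b\in Y_J^m$, we obtain
$$\langle r_ja,b\rangle=s(m)\,(Ca,u_j\omega\bar b)=\langle a,[\Lambda,u_j]b\rangle.$$
Since $n(J,j)=n(J\cup\{j\},j)$, the adjoints of our differentials are
\begin{equation}\label{eq kahler}
\partial^\dagger=-[\Lambda,\partial'],\qquad\partial'^\dagger=[\Lambda,\partial].
\end{equation}

\textit{Step 3: the two Laplacians.} Take the commutator of $\Lambda$ with $\partial\partial'+\partial'\partial=0$. By \eqref{eq kahler}, the result is
$$\partial\partial^\dagger+\partial^\dagger\partial=\partial'\partial'^\dagger+\partial'^\dagger\partial'.$$
Let $\mathcal K$ be the kernel of this operator. As the form is positive definite, we have orthogonal decompositions
$$\ker\partial=\mathcal K\oplus\im\partial,\qquad\ker\partial'=\mathcal K\oplus\im\partial',$$
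which respect the grading by $|J|$. If $\partial'y=0$, then $y-\partial'z\in\mathcal K\subseteq\ker\partial$ for some $z$, which proves (1). If $y\in\ker\partial\cap\im\partial'$, then $y$ is orthogonal to $\mathcal K$ and so lies in $\im\partial$, which proves (2).
\end{proof}

\subsection{Completion of the proof}
\begin{prop}\label{no middle}
Let $M$ be a reduced $S$-module with submodules $M_0\subseteq M_1$. Suppose that $M_0$ and $M/M_1$ are simple and that $M_1/M_0$ is singular. Then $M_0=M_1$.
\end{prop}
\begin{proof}
Suppose not, and choose $K$ and $K'$ by applying Proposition~\ref{least depth} to $M_1/M_0$. Since $e\ge3$, Lemma~\ref{complete} shows that $\C_J$ is a complete product whenever $|J|$ is $1$ or $2$. Hence
\begin{equation}\label{eq corner}
M_0(F^{(0)})\ne M_1(F^{(0)}),\qquad M_0(F^{(k)})=M_1(F^{(k)})\quad\text{for }k=1,2.
\end{equation}
Let $a\in M_1(F^{(0)})$. By Corollary~\ref{reduced}, $a=\partial'y$ for some $y\in M(F^{(1)})$. The image of $y$ in $(M/M_1)(F^{(1)})$ is annihilated by $\partial'$. Applying Proposition~\ref{ddbar}(1) to $M/M_1$ and lifting, we find $z\in M(F^{(2)})$ with
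$$\partial(y-\partial'z)\in M_1(F^{(2)})=M_0(F^{(2)}).$$
Replacing $y$ by $y-\partial'z$ does not change $\partial'y$. So we may assume that $\partial y\in M_0(F^{(2)})$.

By \eqref{eq relations}, we now have
$$\partial a=\partial\partial'y=-\partial'\partial y\in\partial'M_0(F^{(2)}),\qquad\partial(\partial a)=0.$$
Applying Proposition~\ref{ddbar}(2) to $M_0$, we find $a_0\in M_0(F^{(0)})$ with $\partial a=\partial a_0$. Corollary~\ref{reduced} gives $a=a_0$. Thus $M_1(F^{(0)})=M_0(F^{(0)})$, contradicting \eqref{eq corner}.
\end{proof}

By Proposition~\ref{no middle}, the module $M$ in Lemma~\ref{lifting}(2) is an extension of $L$ by $L'$ which the Schur functor takes to $X$. Hence the injection in Lemma~\ref{lifting}(1) is also surjective. Extensions between different blocks vanish on both sides, so Theorem~\ref{main comparison} follows from Theorem~\ref{quiver schur}(1).

\section{Proof of the theorem on Loewy structure}\label{section loewy}
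\subsection{Radical layers}
\begin{proof}[Proof of Theorem~\ref{main loewy}]
(1) Let $R=S_{>0}$ be the radical of $S$, so that $\rad H=fRf=H_{>0}$. As $S$ and $H$ are basic,
$$\dim fRf/fR^2f=\sum_{\la,\mu}\dim\Ext^1_{\s_n}(L^\la,L^\mu),\qquad\dim fRf/(fRf)^2=\sum_{\la,\mu}\dim\Ext^1_{\h_n}(D^\la,D^\mu),$$
where $\la$ and $\mu$ run over the $e$-regular partitions in the block. These numbers are equal by Theorem~\ref{main comparison}. So the inclusion $(fRf)^2\subseteq fR^2f$ is an equality. By Theorem~\ref{quiver schur}(2), $R^2=S_{\ge2}$. Hence $(H_{>0})^2=H_{\ge2}$, and induction on the degree shows that $H$ is generated by $H_0$ and $H_1$. In particular,
\begin{equation}\label{eq tight}
\rad^kH=H_{\ge k}\qquad\text{for all }k\ge0.
\end{equation}

(2) By \eqref{eq tight} and Theorem~\ref{graded hecke}(1), the required dimension is the coefficient of $v$ in $c_{\la\mu}(v)$. Only the terms with $\nu\in\{\la,\mu\}$ can contribute to this coefficient, and they give the stated value. When $\la=\mu$, that value is zero.

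(3) The $H$-module corresponding to $P^\la$ is $P=H1_\la$, and $\rad^kP=P_{\ge k}$ by \eqref{eq tight}. By Theorem~\ref{graded hecke}(2), $H$ vanishes above degree $2w$, and $H_{2w-k}\,a\neq0$ for every non-zero $a\in H_k$. Taking $a=1_\la$ shows that $P$ has Loewy length $2w+1$. It also follows that a non-zero element of $P_k$ is annihilated by $H_{\ge j}$ if and only if $j>2w-k$. Therefore
$$\soc^jP=P_{\ge2w+1-j}=\rad^{2w+1-j}P,$$
so $P$ is rigid.

(4) The graded $H$-modules corresponding to $P^\la$ and $S^\la$ have simple heads, and are generated in degree $0$. By \eqref{eq tight}, their $k$th radical layers are their components of degree $k$. Now apply Theorem~\ref{graded hecke}(1).
\end{proof}

Hemmer~\cite{Hemmer}, working with restricted labels, conjectured that first row removal induces an injection on $\Ext^1$ between simple modules of symmetric groups in odd characteristic. Part (2) of the next corollary gives a stronger statement for $\h_n$.

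\begin{cor}\label{bipartite}
Let $\la$ and $\mu$ be $e$-regular partitions of $n$.
\begin{enumerate}
\item If $\sigma_e(\la)=\sigma_e(\mu)$, then $\Ext^1_{\h_n}(D^\la,D^\mu)=0$. Hence the Ext-quiver of $\h_n$ is bipartite.
\item If $\la$ and $\mu$ have the same first row, or the same first column, then deleting it from both does not change $\dim\Ext^1(D^\la,D^\mu)$.
\end{enumerate}
\end{cor}
\begin{proof}
Combine Theorem~\ref{main loewy}(2) with Theorem~\ref{v facts}.
\end{proof}

\subsection{Fields of large characteristic}
\begin{cor}
Fix $e\ge3$ and $w\ge0$. There is an integer $p_0$ with the following property. Let $\F$ be a field of characteristic $p>p_0$, let $q\in\F$ have multiplicative order $e$, and let $n$ be arbitrary. Then every weight $w$ block of $\h_{\F,q}(\mathfrak S_n)$ has a bipartite Ext-quiver, and its indecomposable projective modules have Loewy length $2w+1$.
\end{cor}
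\begin{proof}
Two blocks forming a $[w:k]$-pair with $k\ge w$ are Morita equivalent~\cite{Scopes1,Jost}. This reduces us to a finite list of $e$-cores, depending only on $e$ and $w$. So it suffices to treat one core.

The cyclotomic Khovanov--Lauda--Rouquier algebra of this block has an integral form $\Gamma$ which is free of finite rank over $\Z$~\cite{Li}. By~\cite{BK1}, the block over $\F$ is $\Gamma\otimes\F$, and similarly over $\C$. The algebra $\Gamma\otimes\mathbb Q$ is split, as it is cellular~\cite{HM}. Choose a full set of matrix units in a semisimple complement to its radical $\mathfrak r$. Extend this to a basis compatible with the powers of $\mathfrak r$ and with the Peirce decomposition given by the diagonal matrix units.

For a suitable positive integer $N$, this is a basis of $\Gamma[1/N]$, and the $k$th power of $\mathfrak r\cap\Gamma[1/N]$ equals $\mathfrak r^k\cap\Gamma[1/N]$ for every $k$. If $p\nmid N$, the reduction of $\mathfrak r\cap\Gamma[1/N]$ is a nilpotent ideal with split semisimple quotient, so it is the radical of $\Gamma\otimes\F$. The radical layers of the indecomposable projective modules therefore have the same multiplicities over $\F$ as over $\C$. Theorem~\ref{main loewy} and Corollary~\ref{bipartite} now apply.
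\end{proof}

\end{document}
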